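\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\mathfrak{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Lie}{\operatorname{Lie}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\title{On the motion of a thin vortex string in a relativistic superfluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Kalb--Ramond model of vortex strings from the Ginzburg--Landau wave equation, at relativistic speeds and for as long as the limit string is smooth and embedded. When the core size $\eps$ tends to zero, the string is accelerated by a lift of Kutta--Joukowski type, the field that it radiates converges strongly to the one predicted by the model, and this field acts back on the string at order $1/|\log\eps|$.
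\end{abstract}

\section{Introduction}

This paper is concerned with a vortex line in a relativistic superfluid, and with the law that it obeys when its core shrinks to a curve.

We begin with the equation for a core of size $\eps$. Let $n\in\{2,3\}$, let $\T^n$ be a flat torus of any size, and give $\R\times\T^n$ the metric $g=-dt^2+dx^2$. The fluid is described by a complex function $u$ which solves
\begin{equation}\label{NLW}
\Box u=\frac{1}{\eps^2}(|u|^2-1)u,\qquad \Box=-\partial_t^2+\Delta .
\end{equation}
In cosmology the vortices of \eqref{NLW} are called global strings, or axion strings. We denote by a dot the scalar product of $\mathbb{C}=\R^2$, by $Xu$ the derivative of $u$ along a vector field $X$, and by $|\partial u|$ the Euclidean norm of its space-time gradient. The potential energy, the current, the vorticity and the stress-energy tensor are
\begin{gather*}
W(u)=\frac{(1-|u|^2)^2}{4\eps^2},\qquad j(u)=(iu)\cdot du,\qquad J(u)=\tfrac12\,dj(u),\\
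S(u)(X,Y)=Xu\cdot Yu-\Big(\tfrac12 g^{-1}(du,du)+W(u)\Big)g(X,Y).
\end{gather*}
Thus $J(u)(X,Y)=(iXu)\cdot Yu$. A vortex has circulation $2\pi$ and a mass close to $\pi L$ per unit length, where
\[
L:=|\log\eps| .
\]
An ambient flow competes with this inertia when it is of size $L$. We therefore fix a smooth real solution $\phi$ of $\Box\phi=0$, which may be zero, and we write
\[
u=e^{iL\phi}w,\qquad U=\nabla\phi .
\]

For small $\eps$, physicists replace \eqref{NLW} by the model of Kalb and Ramond \cite{KR}, in which an infinitely thin string is coupled to a massless field; see \cite{LR,VV,DS,DQ} and the matched asymptotics of Neu \cite{Neu}. The model makes three predictions.
\begin{itemize}
\item[(I)] The string is accelerated by its own tension and by a lift due to the ambient flow.
\item[(II)] Away from the string the field has modulus one, and its phase solves a linear wave equation. This wave carries all the energy that leaves the string.
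\item[(III)] The wave pushes back on the string, and shifts it by an amount of order $1/L$.
\end{itemize}
Jerrard \cite{J11} proved (I) when there is no ambient flow. As far as we know, the coupling between the string and the field, that is, the lift in (I) and both (II) and (III), has only been derived formally at relativistic speeds. Our purpose is to prove the three predictions.

\medskip
We first describe the limit string. Let $\Gamma$ be a smooth embedded timelike submanifold of codimension two, defined for $t$ in a neighbourhood of $[0,T]$ and compact over compact time intervals. We parametrize it by $\sigma=(\tau,s)$, where $\tau=t$ and $s$ is constant along the curves orthogonal to the sections $\{t=\text{const}\}$ of $\Gamma$. When $n=2$, $s$ labels the vortices, $ds$ is the counting measure and derivatives in $s$ are absent. Let $(\nu_1,\nu_2)$ be an orthonormal normal frame which is parallel along these curves. We use it to identify normal vectors with elements of $\R^2$. For any vector $V$ at a point of $\Gamma$ we set $V_\alpha=g(V,\nu_\alpha)$ and $V^\perp=V_1\nu_2-V_2\nu_1$. Let $h$ be the second fundamental form of $\Gamma$ and $H$ its trace. We assume throughout that $\Gamma$ obeys the law predicted in (I):
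\begin{equation}\label{law}
H=2U^\perp .
\end{equation}

The map $(\sigma,y)\mapsto\sigma+y_1\nu_1+y_2\nu_2$ defines coordinates near $\Gamma$. We call $\theta$ the polar angle of $y$ and $\Theta\,d\sigma\,dy$ the volume element. The coordinate $\tau$ extends to a time function on space-time (Section \ref{sec:coord}). For a sufficiently small $r_0>0$ we put
\[
M=\{0\leq\tau\leq T\},\qquad \Sigma_t=\{\tau=t\},\qquad \cT=M\cap\{|y|\leq r_0\}.
\]
Cauchy data are given on $\Sigma_0$, which is $\{t=0\}$ if the string starts at rest. When no measure is displayed, we integrate against the volume on $M$, the volume divided by $d\tau$ on $\Sigma_t$, and the area on $\Gamma$.

We next introduce the quantities which compare a field $w$ with $\Gamma$. A smooth vector field on $M$ is called \emph{tangent} if it is tangent to $\Gamma$. We fix tangent fields $X_1,\dots,X_N$ which generate all the others over $C^\infty(M)$. We also fix a smooth radial function $\chi(y)$, compactly supported in $\{|y|<r_0\}$, with $0\leq\chi\leq1$, $\chi(0)=1$ and $1-\chi\geq c|y|^2$ in this disc. Let $d=|y|$ in $\cT$ and $d=r_0$ elsewhere, and set
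\begin{gather*}
G(w)=\sum_k|X_kw|^2+d^2W(w),\qquad e(w)=\tfrac12|\nabla_yw|^2+W(w),\qquad J_{12}=J(w)(\partial_{y_1},\partial_{y_2}),\\
f(\sigma)=\frac1\pi\int\chi J_{12}\,dy,\qquad Z(\tau)=L\int|f(\tau,s)-1|\,ds,\qquad
\cC[b]=\int_{\cT}b\,\big(e(w)-L\chi J_{12}\big)\,d\sigma\,dy .
\end{gather*}
The function $f$ counts the vortices near the centre of a normal disc, and $\cC[b]$ is the renormalized energy of these discs with a smooth weight $b$. We write $\cC^0[b]$ for the same integral over $\cT\cap\Sigma_0$, against $ds\,dy$. An index $\eps$ means that $w=w_\eps$.

\begin{Theorem}\label{T1}
Let $u_\eps=e^{iL\phi}w_\eps$ be smooth solutions of \eqref{NLW} on $M$ such that
\begin{equation}\label{H0}
\int_{\Sigma_0}|\partial w_\eps|^2+W(w_\eps)\leq C_0L ,
\end{equation}
and suppose that $\Delta_\eps:=1+\int_{\Sigma_0}G(w_\eps)+Z_\eps(0)+|\cC^0_\eps[\Theta]|$ is at most $L$. Then, for small $\eps$,
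\begin{equation}\label{mainbound}
\int_MG(w_\eps)+\sup_{[0,T]}Z_\eps\leq C\Delta_\eps ,
\end{equation}
and for all smooth vector fields $X,Y$ on $M$,
\begin{equation}\label{rate}
\Big|\int_MJ(w_\eps)(X,Y)-\pi\int_\Gamma(X_1Y_2-X_2Y_1)\Big|\leq C(X,Y)\Big(\frac{\Delta_\eps}{L}\Big)^{1/2},
\end{equation}
where $X_\alpha$, $Y_\alpha$ are the normal components of $X$, $Y$.
\end{Theorem}

So the vorticity follows \eqref{law} as soon as $\Delta_\eps=o(L)$. To describe the radiation, we fix a smooth map $v:M\setminus\Gamma\to\mathbb{S}^1$ equal to $e^{i\theta}$ in $\cT$. Such a map exists, for a suitable choice of the frame, when the oriented sections of $\Gamma$ bound in $\T^n$. Given Cauchy data in $H^1\times L^2$ on $\Sigma_0$, the \emph{Kalb--Ramond field} is
\begin{equation}\label{KR}
w_*=v\,e^{i\psi},\qquad\text{where}\qquad \Box\psi=-\div j(v)\quad\text{in }M
\end{equation}
(see Proposition \ref{P:KR}). Its current is divergence free, is closed off $\Gamma$, and has circulation $2\pi$ around $\Gamma$. Let $\gamma$ be the core constant of \cite{BBH}: the least value of $\int e(w)\,dy$ on the unit disc with $w=e^{i\theta}$ on the boundary is $\pi L+\gamma+o(1)$. We define
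\begin{equation}\label{fp}
\cC_*[b]=\lim_{\delta\to0}\Big(\frac12\int_{\cT\cap\{|y|>\delta\}}b\,|\nabla_yw_*|^2\,d\sigma\,dy+(\pi\log\delta+\gamma)\int b(\sigma,0)\,d\sigma\Big),
\end{equation}
and $\cC^0_*[b]$ in the same way on $\Sigma_0$. The data are called \emph{well prepared} if \eqref{H0} holds and
\begin{equation}\label{WP}
\begin{gathered}
w_\eps\to w_*\ \text{ and }\ X_kw_\eps\to X_kw_*\ \text{ in }L^2(\Sigma_0)\text{ for all }k,\qquad \int_{\Sigma_0}d^2W(w_\eps)\to0,\\
Z_\eps(0)\to0,\qquad \cC^0_\eps[\Theta]\to\cC^0_*[\Theta].
\end{gathered}
\end{equation}
Such data exist for every choice of the Cauchy data of $\psi$ (Section \ref{sec:data}). The next two theorems are the main results of the paper.

\begin{Theorem}\label{T2}
Let $u_\eps=e^{iL\phi}w_\eps$ be smooth solutions of \eqref{NLW} with well prepared data. Then, as $\eps\to0$,
\begin{itemize}
\item $w_\eps\to w_*$ and $Xw_\eps\to Xw_*$ strongly in $L^2(M)$ for every tangent field $X$, and $\int_Md^2W(w_\eps)\to0$;
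\item in particular $w_\eps\to w_*$ in $H^1_{loc}(M\setminus\Gamma)$ and $S(w_\eps)\to S(w_*)$ in $L^1_{loc}(M\setminus\Gamma)$;
\item $Z_\eps\to0$ uniformly, and $\cC_\eps[b]\to\cC_*[b]$ for every smooth $b$.
\end{itemize}
\end{Theorem}

The shift of the string, magnified $L$ times, is the normal vector field
\[
z_\eps(\sigma)=\frac L\pi\int y\,\chi J_{12}(w_\eps)\,dy .
\]
We let the indices $A,B$ run over $\{\tau,s\}$, and write $\nabla_A$ for covariant derivatives along $\Gamma$ and $U^A$ for the tangential components of $U$. The linearization of $H-2U^\perp$ at $\Gamma$ is the wave operator
\[
\cL z=\nabla^A\nabla_Az+(z\cdot h^{AB})h_{AB}-2(\partial_zU)^\perp+2(U^A\nabla_Az)^\perp ,
\]
where $\partial_zU$ is the derivative of $U$ in the direction $z$.

\begin{Theorem}\label{T3}
Under the assumptions of Theorem \ref{T2}, $\pi\cL z_\eps\to F$ in the sense of distributions on $\Gamma\cap\{0<\tau<T\}$. The force $F$ is given, for a normal test field $\Xi(\sigma)$, by
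\begin{equation}\label{defF}
\langle F,\Xi\rangle=-\lim_{\delta\to0}\Big(\int_{\cT\cap\{|y|>\delta\}}S(w_*):\nabla(\chi\Xi)+(\pi\log\delta+\gamma)\int_\Gamma H\cdot\Xi\Big).
\end{equation}
If $\psi-\frac12(H\cdot y^\perp)\log|y|$ is of class $C^1$ near $\Gamma$, and $P$ denotes its gradient, then
\begin{equation}\label{KJ}
F=2\pi P^\perp+(\pi-\gamma)H .
\end{equation}
\end{Theorem}

Equation \eqref{law} is a relativistic Kutta--Joukowski law. If $n=2$, $U=\mu(1,V)$ and all the velocities are small, it reduces to $\pi x''=2\pi\mu\,(x'-V)^\perp$. This has the form found by Glass, Lacave and Sueur \cite{GLS} for a shrinking solid with circulation in a perfect fluid. If $n=3$ and $\phi=-\mu t$, it reads $x_{tt}-x_{ss}=2\mu\,x_s\times x_t$ in conformal coordinates, which is the equation of Lund and Regge \cite{LR}. Theorem \ref{T3} with \eqref{KJ} is the linearization at $\Gamma$ of
\[
(\pi L+\gamma-\pi)\,H=2\pi\,(LU+P)^\perp .
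\]
Thus the radiation reaction is again a lift, produced by the regular part $P$ of the string's own field, and the tension is renormalized. This is the structure predicted by Dabholkar and Quashnock \cite{DQ}.

Let us compare with what is known. For $n=2$ and speeds which tend to zero with $\eps$, the dynamics were derived by Jerrard \cite{J99} and Lin \cite{Lin}, and with a background charge by Yu \cite{Yu}. At relativistic speeds the closest result is \cite{J11}, which essentially contains Theorem \ref{T1} for $\phi=0$; see also the conditional result \cite{BNO}. The estimates of \cite{J11} leave an error of order one in the energy, which is the size of the whole radiated energy. Related results concern forced interfaces \cite{GJ} and gauged strings \cite{CzJ}, which have no long-range field. For the Gross--Pitaevskii equation, whose filaments obey a first order law, solutions close to a given binormal flow are constructed in \cite{dPJMW}.

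Our scheme resembles that of \cite{GLS}, whose use of a Blasius formula we follow for \eqref{KJ}. There one works in the frame of the body, and one obtains uniform bounds from the energy after subtracting its terms in $\log\eps$, which involve only conserved circulations. The force is then given by a Blasius formula, in which the square of the circulation field drops out and the cross term is the lift. Here the core plays the part of the body. It is not rigid, and the term to be subtracted is $L$ times a weighted flux of vorticity. This flux is not conserved, but by \eqref{law} its variation cancels the work of the lift. The limit field satisfies the same energy identity, which forces equality in a sharp lower bound and gives Theorem \ref{T2}. Tilting the normal discs in that lower bound then identifies the momentum of the core up to $o(1)$, and gives Theorem \ref{T3}.

Several tools are borrowed from other sources. Weighted energy estimates in normal coordinates are due to Jerrard \cite{J11}, and the comparison of an energy with a weighted flux is close to the method of Jerrard and Smets \cite{JSm}. The use of a sharp lower bound to rule out energy defects goes back to \cite{CJ,LX}. Lemma \ref{L:prod} is a rough form of the product estimate of Sandier and Serfaty \cite{SS04}, which was made quantitative in \cite{S17}.

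\begin{Remark}
It has been debated since \cite{Davis,HS} whether global strings lose their energy to long waves, or to waves of all lengths down to $\eps$. Theorem \ref{T2} gives the first answer for smooth well prepared strings, over finite times, as $\eps\to0$. We prove nothing about cusps, reconnections or networks of strings.
\end{Remark}

\begin{Remark}
Theorem \ref{T3} determines $z_\eps$ only up to free oscillations of the string, and we do not claim that $z_\eps$ converges. Indeed \eqref{WP} tolerates initial shifts much larger than $1/L$.
\end{Remark}

The text is arranged in the following way. Section \ref{sec:rep} describes the coordinates and the field $w_*$. In Section \ref{sec:eq} we write the equations in these coordinates and obtain the renormalized energy identity. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{sec:ap}, \ref{sec:lim} and \ref{sec:force}. Two lemmas are postponed to Section \ref{sec:tech}, and well prepared data are built in Section \ref{sec:data}.

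\section{Representation of the field near the string}\label{sec:rep}

\subsection{Normal coordinates}\label{sec:coord}

We write $\partial_\alpha=\partial_{y_\alpha}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\partial_\theta=y^\perp\cdot\nabla_y$. The normal connection has the form $\nabla_AV=\partial_AV+\omega_AV^\perp$, with $\omega_\tau=0$. Differentiating the coordinate map shows that the fields $D_A=\partial_A-\omega_A\partial_\theta$ are orthogonal to the normal discs, and that
\begin{gather}
g^{-1}=g^{AB}D_A\otimes D_B+\partial_1\otimes\partial_1+\partial_2\otimes\partial_2,\label{metric}\\
\Theta=\Theta_0\det(\delta_A^B-y\cdot h_A^B)=\Theta_0\Big(1-H\cdot y+\tfrac12(H\cdot y)^2-\tfrac12(y\cdot h_{AB})(y\cdot h^{AB})+O(|y|^3)\Big).\label{Theta}
\end{gather}
Here $\Theta_0(\sigma)\,d\sigma$ is the area element of $\Gamma$, and $g^{AB}(\sigma,0)$ is its inverse metric, which we use to raise indices.

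Call $\tau_\Gamma$ the first coordinate. Near $\Gamma$, the covectors $d\tau_\Gamma$ and $dt$ lie in the same open timelike cone, and $|\tau_\Gamma-t|\leq C|y|$. Let $\zeta(r)$ be a cut-off equal to $1$ near $0$, with small support and with $r|\zeta'(r)|$ uniformly small. Then $\tau=t+\zeta(|y|)(\tau_\Gamma-t)$ has a timelike gradient. This is our time function.

We choose $r_0<1/2$ so small that, for $|y|\leq2r_0$, the coordinates are valid, $\tau=\tau_\Gamma$, the field $\partial_\tau$ is timelike, $g^{\tau\tau}<0<g^{ss}$ and $|\Theta/\Theta_0-1|<1/100$. We fix a timelike field $\xi$ on $M$ such that $\xi\tau=1$, and $\xi=\partial_\tau$ near $\cT$.

\subsection{Regular terms}

In $\cT$ the tangent fields are generated by the $\partial_A$ and the $y_\alpha\partial_\beta$. Hence $G(w)$ is comparable to $|\partial_\sigma w|^2+|y|^2e(w)$ in $\cT$, and to $|\partial w|^2+W(w)$ outside. A \emph{regular term} is an expression
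\[
R(w)=\sum_{k,l}c_{kl}\,X_kw\cdot X_lw+c\,d^2W(w)
\]
with bounded coefficients which do not depend on $\eps$. It satisfies $|R(w)|\leq CG(w)$. Examples are $O(|y|^2)e(w)$, and $O(|y|)\,Xw\cdot\partial_\alpha w$ when $X$ is tangent.

\subsection{The Kalb--Ramond field}

Let $\psi_1=\frac12\chi\,(H\cdot y^\perp)\log|y|$.

\begin{Proposition}\label{P:KR}
For Cauchy data in $H^1\times L^2$, equation \eqref{KR} has a unique solution $\psi\in H^1(M)$. There are smooth functions $\psi^k$ such that $\psi^k\to\psi-\psi_1$ in $C^0([0,T];H^1)\cap C^1([0,T];L^2)$ and $\div\big(j(v)+d\psi_1+d\psi^k\big)\to0$ in $L^2(M)$. The limits $\cC_*[b]$ and $\cC^0_*[b]$ exist, and they depend continuously on $\psi$ in this space.
\end{Proposition}

\begin{proof}
By \eqref{metric} and \eqref{Theta}, near $\Gamma$ we have
\[
\Box\theta=-\frac{H\cdot y^\perp}{|y|^2}+O(1),\qquad \Box\psi_1=\frac{H\cdot y^\perp}{|y|^2}+O(|\log|y||).
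\]
The flux of $j(v)+d\psi_1$ through $\{|y|=\delta\}$ tends to $0$ with $\delta$, so its divergence in the sense of distributions belongs to $L^2(M)$. The function $\psi-\psi_1$ thus solves a linear wave equation with a source in $L^2$ and data in $H^1\times L^2$. This gives existence. We obtain $\psi^k$ by smoothing the source and the data, and uniqueness by duality with smooth backward solutions.

Now let $w$ be an $H^1_{loc}$ map from a punctured normal disc to $\mathbb{S}^1$, of degree one. The field $\beta=(iw)\cdot\nabla_yw-\nabla_y\theta$ has no circulation on circles centred at $0$. Therefore
\begin{equation}\label{dev}
\frac12\int_{|y|>\delta}b\,|\nabla_yw|^2\,dy=\int_{|y|>\delta}\Big(\frac{b}{2|y|^2}+\big(b-b(\sigma,0)\big)\nabla_y\theta\cdot\beta+\frac b2|\beta|^2\Big)dy .
\end{equation}
The first term contributes $-\pi b(\sigma,0)\log\delta$ plus a convergent quantity, and the second is bounded by $C|\beta|$. For $w=w_*$ we have $\beta=\nabla_y\psi$, and the last assertion follows.
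\end{proof}

\section{Equations in the frame of the string}\label{sec:eq}

\subsection{Balance laws}

We drop the index $\eps$ when this causes no confusion. The energy of $u$ associated with $\partial_t$ is the same on all the $\Sigma_t$, and it is $O(L^2)$ by \eqref{H0}. It follows that
\begin{equation}\label{crude}
\sup_{t\in[0,T]}\int_{\Sigma_t}|\partial w|^2+W(w)\leq CL^2 .
\end{equation}
In particular $|w|^2-1=O(\eps L)$ in $L^2(\Sigma_t)$. The same bound holds on the leaves of any other fixed foliation of $M$ by spacelike Cauchy surfaces.

The map $w$ solves $\Box w+2iL\,Uw-L^2g(U,U)w=\eps^{-2}(|w|^2-1)w$. Taking the scalar product with $Xw$ and with $iw$, we get
\begin{gather}
(\div S(w))(X)=-2L\,J(U,X)+\tfrac12L^2g(U,U)\,X(|w|^2-1),\label{mom}\\
\div\big(j(w)+L(|w|^2-1)\,d\phi\big)=0.\label{charge}
\end{gather}
The first term on the right of \eqref{mom} is the lift. For a fixed smooth $X$, the integral over $M$ of the second one is $O(\eps L^3)$, by an integration by parts. We will also use
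\begin{equation}\label{Lie}
S(w):\nabla X=-\tfrac12(\Lie_Xg^{-1})(dw,dw)-(\div X)\Big(\tfrac12g^{-1}(dw,dw)+W(w)\Big).
\end{equation}
Finally $dJ=0$. For a smooth function $k(\sigma,y)$ with compact support in $y$, this gives
\begin{equation}\label{vort}
\int k\,\partial_AJ_{12}\,dy=-\int J(\partial_A,\nabla^\perp k)\,dy .
\end{equation}
For vectors $V,V'$ along the normal discs we have $J(V,V'^\perp)=(V\cdot V')J_{12}$.

\subsection{Renormalized energy}

The energy density $S(w)(\xi,-\nabla\tau)$ is comparable to $|\partial w|^2+W(w)$. By \eqref{metric}, in $\cT$ it equals
\[
e(w)+\tfrac12\big(-g^{\tau\tau}|D_\tau w|^2+g^{ss}|D_sw|^2\big).
\]
We define
\[
R_0=S(w)(\xi,-\nabla\tau)-\mathbf{1}_{\cT}\,e,\qquad R_1=R_0+\mathbf{1}_{\cT}\frac{1-\chi}{100}\,e,\qquad R_2=S(w):\nabla\xi+\mathbf{1}_{\cT}\frac{\partial_\tau\Theta}{\Theta}\,e .
\]
These terms are regular. For $R_2$ this follows from \eqref{Lie}, because $\partial_\tau$ leaves the last two terms of \eqref{metric} invariant. Moreover $R_1(w)\geq cG(w)$.

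Let $K$ be a large constant, and put
\begin{gather*}
\rho=e^{-K\tau},\qquad \kappa=e^{-K\tau}-e^{-KT},\qquad \tilde b=\rho\,\Theta-\frac\kappa K\,\partial_\tau\Theta,\\
b_K=\tilde b-\frac{1-\chi}{100}\,\rho\,\Theta,\qquad m_K=\tilde b\,\chi .
\end{gather*}
Note that $0\leq\kappa\leq\rho$ and $\kappa'=-K\rho$. For any pair of weights we write
\[
I_\eps[b,m]=\int_{\cT}\big(b\,e(w_\eps)-L\,mJ_{12}(w_\eps)\big)\,d\sigma\,dy .
\]

\begin{Proposition}\label{P:id}
The field $Y=2U-\Theta^{-1}\nabla^\perp(\Theta\chi)$ is tangent, and
\begin{equation}\label{id}
I_\eps[b_K,m_K]+\int_M\rho R_1(w_\eps)+\frac1K\int_M\kappa\big(R_2(w_\eps)+LJ(\xi,Y)\big)
=\frac{\kappa(0)}K\Big(\cC^0_\eps[\Theta]+\int_{\Sigma_0}R_0(w_\eps)\Big)+o(1).
\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{Theta}, on $\Gamma$ we have $Y=2U+H^\perp$. Hence $Y^\perp=2U^\perp-H$, which vanishes by \eqref{law}.

The divergence theorem, applied to $\kappa S(w)(\xi,\cdot)$, and \eqref{mom} give
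\begin{equation}\label{id1}
\int_MK\rho\,S(\xi,-\nabla\tau)+\kappa\big(S:\nabla\xi+LJ(\xi,2U)\big)=\kappa(0)\int_{\Sigma_0}S(\xi,-\nabla\tau)+o(1).
\end{equation}
An integration by parts in $\tau$ and \eqref{vort} give
\[
\int_{\cT}\Big((K\rho\,\Theta-\kappa\,\partial_\tau\Theta)\chi J_{12}+\kappa J\big(\partial_\tau,\nabla^\perp(\Theta\chi)\big)\Big)d\sigma\,dy=\kappa(0)\int_{\cT\cap\Sigma_0}\Theta\chi J_{12}\,ds\,dy .
\]
We subtract $L$ times this equality from \eqref{id1} and divide by $K$.
\end{proof}

The limit field satisfies the corresponding identity without any remainder.

\begin{Proposition}\label{P:idstar}
One has
\[
\cC_*[b_K]+\int_M\rho R_1(w_*)+\frac1K\int_M\kappa R_2(w_*)=\frac{\kappa(0)}K\Big(\cC^0_*[\Theta]+\int_{\Sigma_0}R_0(w_*)\Big).
\]
Moreover $\div S(w_*)=0$ away from $\Gamma$.
\end{Proposition}

\begin{proof}
Let $w^k=v\,e^{i(\psi_1+\psi^k)}$ and $j^k=j(w^k)$. Off $\Gamma$ we have $\div S(w^k)=(\div j^k)\,j^k$, which gives the last assertion in the limit.

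We apply the divergence theorem to $\kappa S(w^k)(\xi,\cdot)$ outside the tube $\{|y|<\delta\}$. Let $\partial_r$ be the unit radial field. It is orthogonal to $\xi$, so the flux density through $\{|y|=\delta\}$ is $\kappa\,j^k(\partial_\tau)j^k(\partial_r)=O(|\log\delta|)$. The total flux therefore tends to $0$ with $\delta$. Since $Kb_K(\sigma,0)=-\partial_\tau(\kappa\Theta_0)$, we also have
\[
K\int b_K(\sigma,0)\,d\sigma=\kappa(0)\int\Theta_0(0,s)\,ds ,
\]
so the terms in $\pi\log\delta+\gamma$ are the same on both sides. Letting $\delta\to0$, we obtain the identity for $w^k$, up to the error $K^{-1}\int_M\kappa\,(\div j^k)\,j^k(\xi)$. As $j^k(\xi)$ is bounded in $L^2$, Proposition \ref{P:KR} allows us to let $k\to\infty$.
\end{proof}

\section{A priori estimates}\label{sec:ap}

\subsection{Vorticity}

The two lemmas of this subsection hold for any smooth maps which satisfy \eqref{crude}; they do not use the equation. For a real $1$-form $\cA$ we write
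\[
X^{\cA}w=Xw-i\cA(X)w,\qquad G^{\cA}(w)=\sum_k|X_k^{\cA}w|^2 .
\]

\begin{Lemma}\label{L:prod}
Fix $p\geq1$. Let the vector fields $X,Y$ and the form $\cA$ have $W^{1,\infty}(M)$ norms at most $L^p$, and let $t\in[0,T]$. Then
\[
L\,\Big|\int_{M\cap\{\tau<t\}}J(w)(X,Y)\Big|\leq C\int_{M\cap\{\tau<t\}}\big(|X^{\cA}w|^2+|Y^{\cA}w|^2\big)+o(1).
\]
The constant $C$ depends only on $n$, and the $o(1)$ is uniform in $X$, $Y$, $\cA$ and $t$.
\end{Lemma}

This lemma is proved in Section \ref{sec:tech}. Its first use is to control the number of vortices in the normal discs.

\begin{Lemma}\label{L:flux}
For every fixed smooth form $\cA$, and uniformly in $t\in[0,T]$,
\[
Z(t)\leq Z(0)+C\int_{M\cap\{\tau<t\}}G^{\cA}(w)+o(1),
\]
where $C$ does not depend on $\cA$. Consequently
\begin{equation}\label{Zint}
\int_0^T\rho Z\,d\tau\leq\frac{Z(0)}K+\frac CK\int_M\rho\,G^{\cA}(w)+o(1).
\end{equation}
\end{Lemma}

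\begin{proof}
By \eqref{vort}, $\pi\partial_Af=-\int J(\partial_A,\nabla^\perp\chi)\,dy$. In particular $\int|\partial_sf|\,ds\leq CL^2$ at all times, by \eqref{crude}. Let $\zeta(s)$ be the sign of $f(t,s)-f(0,s)$, mollified at the scale $L^{-4}$. Then
\[
L\int|f(t,s)-f(0,s)|\,ds\leq\frac L\pi\,\Big|\int_{\cT\cap\{\tau<t\}}\zeta\,J(\partial_\tau,\nabla^\perp\chi)\,d\sigma\,dy\Big|+\frac CL .
\]
The fields $\partial_\tau$ and $\nabla^\perp\chi$ are tangent, $|\zeta|\leq1$ and $|\zeta'|\leq CL^4$. Lemma \ref{L:prod} gives the first estimate, and Fubini's theorem gives the second.
\end{proof}

\subsection{Energy of a normal disc}

The next lemma, also proved in Section \ref{sec:tech}, concerns a single disc.

\begin{Lemma}\label{L:slice}
Let $b,m$ be $\Lambda$-Lipschitz functions on $\{|y|\leq r_0\}$, with $m=0$ on the boundary and
\begin{equation}\label{adm}
m\leq b,\qquad|b-1|<\tfrac1{25},\qquad|m-\chi|<\tfrac1{25}.
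\end{equation}
For a smooth map $w$ on this disc, set $E=\int e\,dy$ and $I=\int(be-LmJ_{12})\,dy$. The following holds for small $\eps$.
\begin{itemize}
\item[(i)] $I\geq\frac9{10}E-\pi Lf-1$.
\item[(ii)] If $E\geq\frac32\pi L$ or $|f-1|\geq\frac12$, then $I\geq L-4\pi L|f-1|$.
\item[(iii)] Otherwise there is a point $y_0$ such that $\chi(y_0)=f+o(1)$ and, for each $\delta\in(0,\delta_0]$,
\[
I\geq\int_{|y-y_0|>\delta}be\,dy+b(y_0)(\pi\log\delta+\gamma)-\pi\Lambda\delta-o(1).
\]
\end{itemize}
Here $\delta_0>0$ depends only on $\chi$ and $\Lambda$. The smallness of $\eps$ and the terms $o(1)$ are uniform in $w$, $b$ and $m$. In all cases, therefore, $I\geq-C-4\pi L|f-1|$.
\end{Lemma}

We call a pair $(b,m)$ of smooth functions on $\cT$ \emph{admissible} if $b_0(\sigma):=b(\sigma,0)$ is positive, $m$ vanishes for $|y|=r_0$, and $(b/b_0,m/b_0)$ satisfies \eqref{adm} on each disc. By the choice of $r_0$, the pair $(b_K,m_K)$ is admissible for large $K$. For this pair $b_0\leq C\rho$, and $\Lambda$ may be taken independent of $K$.

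\subsection{Proof of Theorem \ref{T1}}

\noindent{\bf 1.} In this step $c$ and $C$ do not depend on $K$. By Lemma \ref{L:slice} and \eqref{Zint} with $\cA=0$,
\[
I_\eps[b_K,m_K]\geq-C\int_0^T\rho\,(1+Z)\,d\tau\geq-C\Delta_\eps-\frac CK\int_M\rho\,G .
\]
Lemma \ref{L:prod}, applied to the tangent fields $\kappa\rho^{-1/2}\xi$ and $\rho^{1/2}Y$, gives for every smooth $\cA$
\begin{equation}\label{work}
L\,\Big|\int_M\kappa J(\xi,Y)\Big|\leq C\int_M\rho\,G^{\cA}+o(1).
\end{equation}
We take $\cA=0$ and insert both bounds in \eqref{id}. This yields
\[
\Big(c-\frac CK\Big)\int_M\rho\,G\leq C\Delta_\eps .
\]
We fix $K$ large. With Lemma \ref{L:flux} we obtain \eqref{mainbound}. Returning to \eqref{id}, we also see that
\begin{equation}\label{Iup}
I_\eps[b_K,m_K]\leq C\Delta_\eps .
\end{equation}

\noindent{\bf 2.} From \eqref{mainbound}, \eqref{Iup} and Lemma \ref{L:slice}(i) we get $\int_M|\partial w|^2\leq CL$. Let now $X,Y$ be arbitrary, and let $k(\sigma)$ be the integrand on $\Gamma$ in \eqref{rate}. The bivector
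\[
X\wedge Y-k\,\frac{\Theta_0}{\Theta}\,\chi\,\partial_1\wedge\partial_2
\]
is a finite sum of terms $X'\wedge Y'$ with $X'$ tangent and $Y'$ smooth. Lemma \ref{L:prod}, applied to $\lambda X'$ and $\lambda^{-1}Y'$ with $\lambda^4=L/\Delta_\eps$, shows that $L|\int_MJ(X',Y')|\leq C(L\Delta_\eps)^{1/2}$. The remaining part of $\int_MJ(X,Y)$ is $\pi\int_\Gamma kf=\pi\int_\Gamma k+O(\Delta_\eps/L)$. This proves \eqref{rate}. \qed

\section{Passage to the limit}\label{sec:lim}

\subsection{A lower bound}

For a map $w$, let $\cC^\delta[b](w)$ be the expression in parentheses in \eqref{fp}, with $w$ in place of $w_*$.

\begin{Proposition}\label{P:lb}
Let $(b,m)$ be admissible. Let $w_\eps$ be any smooth maps which converge weakly to $w_\infty$ in $H^1_{loc}(\cT\setminus\Gamma)$, and for which $\int_0^TZ_\eps\,d\tau$ is bounded. Then
\[
\liminf_{\eps\to0}I_\eps[b,m]\geq\limsup_{\delta\to0}\cC^\delta[b](w_\infty)-4\pi\limsup_{\eps\to0}\int b_0\,L|f_\eps-1|\,d\sigma .
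\]
\end{Proposition}

\begin{proof}
We may pass to a subsequence along which $I_\eps[b,m]$ tends to its lower limit, and assume that it is bounded above. By Lemma \ref{L:slice}, the discs which fall under case (ii) then form a set of measure $O(1/L)$. Those for which $|f_\eps-1|>L^{-1/2}$ form a set of measure $O(L^{-1/2})$. These two sets together contribute at least $-4\pi\int b_0L|f_\eps-1|\,d\sigma-o(1)$.

Let $\Omega_\eps$ be the set of the remaining $\sigma$. There (iii) applies, and $y_0\to0$ uniformly because $1-\chi(y_0)\geq c|y_0|^2$. For $\delta<\delta'$, the contribution of $\Omega_\eps$ is thus at least
\[
\frac12\int_{|y|>\delta'}\mathbf{1}_{\Omega_\eps}\,b\,|\nabla_yw_\eps|^2\,d\sigma\,dy+(\pi\log\delta+\gamma)\int b_0\,d\sigma-C\delta-o(1).
\]
The functions $\mathbf{1}_{\Omega_\eps}\nabla_yw_\eps$ converge weakly to $\nabla_yw_\infty$ in $L^2(\{|y|>\delta'\})$. We let $\eps\to0$, then $\delta'\downarrow\delta$, and then $\delta\to0$.
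\end{proof}

\subsection{Compactness and characterization of the limit}

From now on the data are well prepared, so that $\Delta_\eps$ is bounded. By \eqref{mainbound} and \eqref{crude}, a subsequence of $w_\eps$ converges to a map $w_\infty$ of modulus one, strongly in $L^2(M)$ and weakly in $H^1_{loc}(M\setminus\Gamma)$. Moreover $X_kw_\eps\rightharpoonup X_kw_\infty$ in $L^2(M)$. Let us show that $w_\infty=w_*$.

\medskip
\noindent{\bf 1.} {\it Behaviour near the string.} We have $\pi f_\eps=-\frac12\int j(w_\eps)(\nabla^\perp\chi)\,dy$, and $f_\eps\to1$ in $L^1$. Since $\nabla^\perp\chi$ is tangent, we can pass to the limit. We find that $w_\infty$ has degree one on almost every punctured normal disc.

By \eqref{Iup} and Proposition \ref{P:lb}, $\cC^\delta[b_K](w_\infty)$ is bounded above as $\delta\to0$. Formula \eqref{dev} then shows that $\nabla_y(w_\infty\bar v)\in L^2(\cT)$. The derivatives in $\sigma$ are in $L^2$ as well. As $\Gamma$ has codimension two, there are radial cut-offs $\zeta_\delta(y)$ which vanish near $\Gamma$ and tend to $1$ in $H^1$. It follows that $w_\infty\bar v\in H^1(M;\mathbb{S}^1)$. Its trace on $\Sigma_0$ is $e^{i\psi}$, so it has a lifting: $w_\infty=v\,e^{i\psi_\infty}$, where $\psi_\infty\in H^1(M)$ and $\psi_\infty=\psi$ on $\Sigma_0$.

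\medskip
\noindent{\bf 2.} {\it The equation.} Let $\zeta$ be smooth, vanishing on $\Sigma_T$ and near $\Gamma$. The field $\nabla\tau$ is tangent, so \eqref{charge} and \eqref{WP} give in the limit
\[
\int_Mg^{-1}\big(j(v)+d\psi_\infty,d\zeta\big)=-\int_{\Sigma_0}\zeta\,j(w_*)(\nabla\tau).
\]
The restriction near $\Gamma$ is removed by multiplying by $\zeta_\delta$, because $d\psi_\infty\in L^2$ and $g^{-1}(d\theta,d\zeta_\delta)=0$. Thus $\psi_\infty$ solves the same Cauchy problem as $\psi$, and $w_\infty=w_*$ by Proposition \ref{P:KR}.

\subsection{Strong convergence: proof of Theorem \ref{T2}}\label{sec:strong}

\noindent{\bf 1.} Along a further subsequence, the defect
\[
\dd=\lim_{\eps\to0}\int_M\rho\,\Big(\sum_k|X_k(w_\eps-w_*)|^2+d^2W(w_\eps)\Big)
\]
exists. In this step $c$ and $C$ again do not depend on $K$. Expanding the squares and using the weak convergence, we get
\[
\liminf\int_M\rho\,\big(R_1(w_\eps)-R_1(w_*)\big)\geq c\,\dd,\qquad
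\limsup\Big|\int_M\kappa\,\big(R_2(w_\eps)-R_2(w_*)\big)\Big|\leq C\dd .
\]
Next, we have
\[
X_k^{\cA}w_\eps=X_k(w_\eps-w_*)+i\big(j(w_*)(X_k)\,w_*-\cA(X_k)\,w_\eps\big).
\]
By cutting off $j(w_*)$ near $\Gamma$ and smoothing it, we find smooth forms $\cA$ for which all the $\cA(X_k)$ are as close as we like to $j(w_*)(X_k)$ in $L^2(M)$. Hence
\begin{equation}\label{gauge}
\inf_{\cA}\ \limsup_{\eps\to0}\int_M\rho\,G^{\cA}(w_\eps)\leq2\dd .
\end{equation}
By \eqref{work} and \eqref{gauge}, $\limsup L|\int_M\kappa J(\xi,Y)|\leq C\dd$. By Proposition \ref{P:lb}, \eqref{Zint} and \eqref{gauge},
\[
\liminf I_\eps[b_K,m_K]\geq\cC_*[b_K]-\frac CK\,\dd .
\]
The right side of \eqref{id} converges to the right side in Proposition \ref{P:idstar}, by \eqref{WP}. Subtracting the two identities, we arrive at $(c-C/K)\,\dd\leq0$. If $K$ has been taken large enough, then $\dd=0$. The limit does not depend on the subsequence, so the first two items of the theorem hold.

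\medskip
\noindent{\bf 2.} Since $\dd=0$, the estimate \eqref{gauge} and Lemmas \ref{L:prod} and \ref{L:flux} show that $Z_\eps\to0$ uniformly and that
\begin{equation}\label{negl}
L\int_MJ(w_\eps)(X,X')\to0\qquad\text{for all tangent fields }X,X'.
\end{equation}
All regular terms converge in $L^1(M)$. Comparing the two identities once more, we get
\begin{equation}\label{equality}
I_\eps[b_K,m_K]\to\cC_*[b_K].
\end{equation}
Let $b$ be any smooth function. Since $b_K-m_K\geq c\rho(1-\chi)$, the pair $(b_K+\lambda b,\,m_K+\lambda b\chi)$ is admissible for small $|\lambda|$. Proposition \ref{P:lb} and \eqref{equality} give $\liminf\lambda\,\cC_\eps[b]\geq\lambda\,\cC_*[b]$ for both signs of $\lambda$. This is the last item. \qed

\section{Force on the string}\label{sec:force}

\subsection{Momentum of the core}

The mixed stresses $\partial_Aw\cdot\partial_\alpha w$ are not regular terms, and the Cauchy--Schwarz inequality only bounds their integrals by $o(L^{1/2})$. We compute them by tilting the discs. Let $(e_1,e_2)$ be the canonical basis of $\R^2$.

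\begin{Proposition}\label{P:mixed}
Let $X=X^A(\sigma)\partial_A$ be smooth with compact support in $\{0<\tau<T\}$, and let $\alpha\in\{1,2\}$. Then
\[
\int_{\cT}\big(Xw_\eps\cdot\partial_\alpha w_\eps-L\chi J(w_\eps)(X,e_\alpha^\perp)\big)\,d\sigma\,dy\longrightarrow\lim_{\delta\to0}\int_{\cT\cap\{|y|>\delta\}}Xw_*\cdot\partial_\alpha w_*\,d\sigma\,dy .
\]
\end{Proposition}

\begin{proof}
The last integrand is $X\psi\,(\partial_\alpha\theta+\partial_\alpha\psi)$. An integration by parts in $\sigma$ in the first product shows that the limit in $\delta$ exists, also with a smooth weight, because $\psi\in L^4$ and $\partial_\alpha\theta\in L^{4/3}$.

Let $\tilde\chi(y)$ be a cut-off equal to $1$ for $|y|\leq r_0$ and supported in $\{|y|<2r_0\}$. For small $\lambda$ we use the flow of $X$ to define
\[
\Phi(\sigma,y)=\big(\exp(\lambda\tilde\chi(y)y_\alpha X)\,\sigma,\ y\big),\qquad w_\eps'=w_\eps\circ\Phi .
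\]
The map $\Phi$ is a diffeomorphism of $M$ which is the identity on $\Gamma$ and near $\Sigma_0\cup\Sigma_T$. The surfaces $\Phi(\Sigma_t)$ are spacelike, so $w'_\eps$ satisfies \eqref{crude}. Tangent fields are mapped to tangent fields, so $X_kw'_\eps\to X_k(w_*\circ\Phi)$ in $L^2(M)$. As in Section \ref{sec:strong}, Lemma \ref{L:flux} shows that the function $Z$ associated with $w'_\eps$ tends to $0$ uniformly.

Let $(b',m')$ be $(b_K\circ\Phi,m_K\circ\Phi)$ multiplied by the Jacobian of $\Phi$ with respect to $d\sigma\,dy$. This pair is admissible for small $|\lambda|$, and $b'=b_K$ on $\Gamma$. In $\cT$ we have $\partial_\alpha w'_\eps=(\partial_\alpha w_\eps+\lambda Xw_\eps)\circ\Phi$, while the other normal derivative is simply composed with $\Phi$. After a change of variables, the quantity $I[b',m']$ for $w'_\eps$ is therefore
\[
I_\eps[b_K,m_K]+\lambda\int_{\cT}\big(b_KXw_\eps\cdot\partial_\alpha w_\eps-Lm_KJ(X,e_\alpha^\perp)\big)\,d\sigma\,dy+\frac{\lambda^2}2\int_{\cT}b_K|Xw_\eps|^2\,d\sigma\,dy .
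\]
By Proposition \ref{P:lb}, and since $\Phi$ preserves $|y|$, its lower limit is at least
\[
\cC_*[b_K]+\lambda\lim_{\delta\to0}\int_{\cT\cap\{|y|>\delta\}}b_KXw_*\cdot\partial_\alpha w_*\,d\sigma\,dy+\frac{\lambda^2}2\int_{\cT}b_K|Xw_*|^2\,d\sigma\,dy .
\]
The first and third terms converge to their counterparts, by \eqref{equality} and Theorem \ref{T2}. As $\lambda$ may have either sign, so does the second.

Finally $b_K=b_0+O(|y|)$ and $m_K=b_0\chi+O(|y|)$. The first remainder produces a regular term, and the second is covered by \eqref{negl}. Replacing $X$ by $X/b_0$ ends the proof.
\end{proof}

\subsection{The equation for the shift}

We now prove the first part of Theorem \ref{T3}.

\medskip
\noindent{\bf 1.} {\it Choice of the test field.} Given $\Xi$, let $q(\sigma)=\omega_A\nabla^A\Xi\in\R^2$, and consider the field along the normal discs
\[
X=\chi\,\big(\Xi+(q\cdot y)\,y^\perp\big).
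\]
The difference $X-\chi\Xi$ is $O(|y|^2)$. Since $\div S(w_*)=0$ off $\Gamma$ and $|y|\,|S(w_*)|$ is integrable, a cut-off argument shows that $\int_MS(w_*):\nabla(X-\chi\Xi)=0$. We may thus replace $\chi\Xi$ by $X$ in \eqref{defF}.

We compute $S(w):\nabla X$ from \eqref{Lie} and \eqref{metric}. The commutator of $D_A$ and $\Xi\cdot\nabla_y$ is $\nabla_A\Xi\cdot\nabla_y$. The symmetric gradient of $(q\cdot y)y^\perp$ is the symmetric part of $q\otimes y^\perp$. Up to regular terms, it follows that
\[
-\tfrac12(\Lie_Xg^{-1})(dw,dw)=D_Aw\cdot(\nabla^A\Xi\cdot\nabla_yw)+\partial_\theta w\cdot(q\cdot\nabla_yw)=\partial_Aw\cdot(\nabla^A\Xi\cdot\nabla_yw).
\]
Therefore
\begin{equation}\label{SX}
\Theta\,S(w):\nabla X=\Theta_0\,\partial_Aw\cdot(\nabla^A\Xi\cdot\nabla_yw)-\div_y(\Theta X)\,e(w)+R(w),
\end{equation}
where $R$ is regular. On $\Gamma$ we have $-\div_y(\Theta X)=\Theta_0\,H\cdot\Xi$.

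\medskip
\noindent{\bf 2.} {\it Limit of the stress.} By \eqref{mom}, the integral over $M$ of $S(w_\eps):\nabla X-2LJ(U,X)$ tends to $0$. We apply Proposition \ref{P:mixed} to the first term of \eqref{SX}, and Theorem \ref{T2} to the other two. We find that the limit \eqref{defF} exists, and that $N_\eps\to\langle F,\Xi\rangle$, where
\[
N_\eps=L\int_{\cT}\Big(\Theta_0\chi\,J\big(\partial_A,(\nabla^A\Xi)^\perp\big)-\chi\div_y(\Theta X)\,J_{12}-2\Theta\,J(U,X)\Big)\,d\sigma\,dy .
\]

\noindent{\bf 3.} {\it Identification of $N_\eps$.} By \eqref{negl}, we may discard the terms $O(|y|^2)J_{12}$ and $O(|y|)J(D_A,\partial_\alpha)$. We use the relations
\[
\div_y(\Theta X)=\Xi\cdot\nabla_y\Theta+\Theta_0\,q\cdot y^\perp+O(|y|^2),\qquad J(\partial_\theta,q^\perp)=(q\cdot y^\perp)J_{12},
\]
and $U=g^{AB}(D_B\phi)D_A+\nabla_y\phi\cdot\nabla_y$. With $V^A=\nabla^A\Xi+2U^A\Xi^\perp$, they give
\[
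N_\eps=L\int_{\cT}\chi\Big(\Theta_0\,J\big(D_A,(V^A)^\perp\big)-\Xi\cdot\big(\nabla_y\Theta+2\Theta\nabla^\perp\phi\big)J_{12}\Big)\,d\sigma\,dy+o(1).
\]
By \eqref{Theta} and \eqref{law},
\[
-\big(\nabla_y\Theta+2\Theta\nabla^\perp\phi\big)=\Theta_0\big((y\cdot h^{AB})h_{AB}-2(\partial_yU)^\perp\big)+O(|y|^2),
\]
where $\partial_yU$ is the derivative of $U$ at $\sigma$ in the direction $y$. For the other term, \eqref{vort} and the equality $J(\partial_\theta,\nabla^\perp k)=(\partial_\theta k)J_{12}$ show that
\[
\int_{\cT}J(D_A,\nabla^\perp k^A)\,d\sigma\,dy=\int_{\cT}(D_Ak^A)\,J_{12}\,d\sigma\,dy
\]
for compactly supported $k^A$. We take $k^A=\Theta_0\chi\,V^A\cdot y$. Then $\nabla^\perp k^A=\Theta_0\chi(V^A)^\perp+O(|y|^2)$ and $D_Ak^A=\Theta_0\chi\,(\nabla_AV^A)\cdot y$. By the definition of $z_\eps$,
\[
N_\eps=\pi\int_\Gamma\Big(z_\eps\cdot\nabla_AV^A+\Xi\cdot\big((z_\eps\cdot h^{AB})h_{AB}-2(\partial_{z_\eps}U)^\perp\big)\Big)+o(1)=\pi\int_\Gamma\Xi\cdot\cL z_\eps+o(1).
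\]
This proves that $\pi\cL z_\eps\to F$.

\subsection{Blasius formula}

It remains to prove \eqref{KJ}. Let $\hat r=y/|y|$ and $\hat\theta=\hat r^\perp$. The divergence theorem turns \eqref{defF} into
\[
\langle F,\Xi\rangle=\lim_{\delta\to0}\Big(\int_{|y|=\delta}\chi\,S(w_*)(\Xi,\hat r)\,\Theta\,\delta\,d\theta\,d\sigma-(\pi\log\delta+\gamma)\int_\Gamma H\cdot\Xi\Big).
\]
On $\{|y|=\delta\}$ the components $j(w_*)(D_A)$ are bounded. The part of $j(w_*)$ along the disc is $\hat\theta/\delta+k$, where
\[
k=(P_1,P_2)-\tfrac12(\log\delta)\,H^\perp+\tfrac12(H\cdot\hat\theta)\,\hat r+o(1).
\]
Hence
\[
S(w_*)(\Xi,\hat r)=-\frac{\Xi\cdot\hat r}{2\delta^2}+\frac{k^\perp\cdot\Xi}{\delta}+O(\log^2\delta).
\]
The first term comes from the square of the circulation field and has mean zero on the circle. It contributes only through the factor $1-\delta H\cdot\hat r$ in $\Theta$, and gives $\frac\pi2\int_\Gamma H\cdot\Xi$. The mean of $k^\perp$ on the circle is $P^\perp+(\frac12\log\delta+\frac14)H+o(1)$. The flux is therefore
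\[
\int_\Gamma\big(2\pi P^\perp+(\pi\log\delta+\pi)H\big)\cdot\Xi+o(1).
\]
The logarithms cancel, and \eqref{KJ} follows. This completes the proof of Theorem \ref{T3}. \qed

\section{Technical results}\label{sec:tech}

\subsection{Planar estimates}

We rely on two known facts. In both, $\zeta$ ranges over the Lipschitz functions which vanish on the boundary of the domain.

\medskip
\noindent{\bf (A)} There are universal constants $\eps_0$ and $C$ with the following property. Let $\Omega\subset\R^2$ be open with diameter at most $1$, let $w\in C^1(\overline\Omega)$ and $\eps<\eps_0$, and suppose that $E:=\int_\Omega e(w)\,dy\leq\eps^{-1/10}$. Then there are points $y_k\in\Omega$ and integers $d_k$ such that
\[
\frac34\pi L\sum_k|d_k|\leq E,\qquad\Big|\int_\Omega\zeta J_{12}\,dy-\pi\sum_kd_k\zeta(y_k)\Big|\leq C\eps^{1/10}(1+E)\Lip\zeta .
\]
This is the vortex ball construction of Jerrard and Sandier together with the Jacobian estimate of Jerrard and Soner \cite{JSo}. We use the form given in \cite[Theorems 4.1 and 6.1]{SSbook}, with balls of total radius $\eps^{1/10}$.

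\medskip
\noindent{\bf (B)} Let $w_\eps$ be $H^1$ maps on the unit disc such that $\sup_{\Lip\zeta\leq1}|\int\zeta J_{12}(w_\eps)\,dy-\pi\zeta(0)|\to0$. Then
\[
\liminf_{\eps\to0}\Big(\int e(w_\eps)\,dy-\pi L\Big)\geq\gamma .
\]
This is the lower bound by the renormalized energy, for one vortex at the centre of a disc; see \cite{AP}, and also \cite{CJ,LX}.

\medskip
From (A) we deduce that, without any restriction on $E$,
\begin{equation}\label{jac}
L\,\Big|\int_\Omega\zeta J_{12}\,dy\Big|\leq\frac43\|\zeta\|_\infty E+CL\eps^{1/20}(1+E)\Lip\zeta .
\end{equation}
Indeed, if $E>\eps^{-1/10}$, an integration by parts bounds $|\int\zeta J_{12}\,dy|$ by
\[
\Lip\zeta\int_\Omega|w|\,|\nabla_yw|\,dy\leq C(E^{1/2}+\eps E)\Lip\zeta\leq C\eps^{1/20}E\Lip\zeta .
\]

\subsection{Proof of Lemma \ref{L:prod}}

We work in the coordinates $(t,x)$. Let $\ell=L^{-2p-5}$. Take a partition of unity $(\zeta_Q)$ subordinate to open cubes $Q$ of side $\ell$, with bounded overlap and $\Lip\zeta_Q\leq C/\ell$. By \eqref{crude}, the cubes which are not contained in the domain of integration contribute $O(\ell L^{2p+3})=o(1)$ to the left side.

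On each other cube we replace $X$, $Y$ and $\cA$ by their values $\bar X$, $\bar Y$ and $\bar\cA$ at the centre. The total error on the left side is again $O(\ell L^{2p+3})$. The errors on $X^{\cA}w$ and $Y^{\cA}w$ are $O(\ell L^{2p+1})$ in $L^2$. We also discard the cubes where $|\bar X\wedge\bar Y|\leq L^{-4}$, which contribute $O(1/L)$.

On a remaining cube, let $\tilde w=e^{-i\varphi}w$, where $\varphi$ is affine and $d\varphi=\bar\cA$. Then $|\bar X\tilde w|=|\bar X^{\bar\cA}w|$, the same holds for $\bar Y$, and
\[
J(\tilde w)=J(w)-\tfrac12\,d(|w|^2-1)\wedge\bar\cA .
\]
After an integration by parts against $\zeta_Q$, the last term contributes in total at most $\eps$ times a power of $L$.

We now slice $Q$ by the planes $(y_1,y_2)\mapsto x_0+y_1\bar X+y_2\bar Y$. In the variables $y$ each slice has diameter at most $C\ell L^{p+4}\leq1$. On it we apply \eqref{jac} to $\tilde w$ and $\zeta_Q$, with $\eps L^2$ in place of $\eps$. This multiplies the potential by $L^{-4}$, and $|\log(\eps L^2)|\geq L/2$. By Fubini's theorem,
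\[
L\,\Big|\int_Q\zeta_Q\,J(\tilde w)(\bar X,\bar Y)\Big|\leq C\int_Q\big(|\bar X\tilde w|^2+|\bar Y\tilde w|^2+L^{-4}W(w)\big)+\eps^{1/20}L^{C(p)} .
\]
The number of cubes is bounded by a power of $L$, and $L^{-4}\int_MW(w)\to0$. Summing over the cubes proves the lemma. \qed

\subsection{Proof of Lemma \ref{L:slice}}

We apply \eqref{jac} to $\zeta=m-\chi$ and get
\[
I\geq\Big(\frac{24}{25}-\frac4{75}-o(1)\Big)E-\pi Lf-o(1),
\]
which gives (i). If $E\geq\frac32\pi L$, then (i) yields $I\geq\frac7{20}\pi L-\pi L|f-1|-1$. If $|f-1|\geq\frac12$, then $f\leq3|f-1|$, and (i) yields $I\geq\frac\pi2L-4\pi L|f-1|-1$. This proves (ii).

In the remaining case we apply (A). Since $E<\frac32\pi L$, we have $\sum|d_k|\leq1$. Since $f>\frac12$, there is exactly one point $y_0$ of nonzero degree, its degree is $+1$, and $\chi(y_0)=f+o(1)\geq\frac13$. We choose $\delta_0\leq1/(2\Lambda)$ smaller than the distance from the support of $\chi$ to the circle $|y|=r_0$.

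Let $E(r)$ be the energy in $\{|y-y_0|<r\}$, where $\eps^{1/20}\leq r\leq\delta_0$. We rescale this disc to the unit disc. The supremum in (B) is then at most $CL\eps^{1/10}/r\leq CL\eps^{1/20}$. As (B) applies to arbitrary sequences, we obtain
\[
E(r)\geq\pi\log(r/\eps)+\gamma-o(1),
\]
uniformly in $r$ and in $w$. Now $b(y)\geq b(y_0)-\Lambda|y-y_0|$, so
\begin{align*}
\int_{|y-y_0|<\delta}be\,dy&\geq\big(b(y_0)-\Lambda\delta\big)E(\delta)+\Lambda\int_0^\delta E(r)\,dr\\
&\geq b(y_0)\big(\pi L+\pi\log\delta+\gamma\big)-\pi\Lambda\delta-o(1).
\end{align*}
On the other hand, (A) gives $L\int mJ_{12}\,dy=\pi Lm(y_0)+o(1)\leq\pi Lb(y_0)+o(1)$. This proves (iii). \qed

\section{Appendix. Well prepared data}\label{sec:data}

Equation \eqref{NLW} is defocusing and energy subcritical for $n\leq3$, so smooth data on $\Sigma_0$ give smooth solutions on $M$. We only have to produce the data $(w_\eps,\xi w_\eps)$.

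Suppose first that the Cauchy data of $\psi$ are smooth. Let $r=\eps^{1/2}$, and let $V_\eps(y)$ minimize $\int e\,dy$ on $\{|y|<r\}$ with boundary values $e^{i\theta}$. Then $|V_\eps|\leq1$, and its energy is $\pi\log(r/\eps)+\gamma+o(1)$. On $\Sigma_0$ we set
\[
w_\eps=V_\eps e^{i\psi}\ \text{ for }|y|<r,\qquad w_\eps=w_*\ \text{ elsewhere},\qquad\xi w_\eps=i\,j(w_*)(\xi)\,w_\eps .
\]
For $|y|<r$ the derivatives $\partial_Aw_\eps$ are bounded, and the integral of $|y|^2e(w_\eps)$ is $O(r^2L)$. This gives \eqref{H0} and the first line of \eqref{WP}.

On each normal disc, $J_{12}$ is supported in $\{|y|\leq r\}$, its integral is $\pi$ and its $L^1$ norm is $O(L)$. The energies of $w_\eps$ and $V_\eps$ in $\{|y|<r\}$ differ by $O(rL^{1/2})$. Hence $Z_\eps(0)\to0$ and
\[
\int_{|y|<r}\Theta\,\big(e(w_\eps)-L\chi J_{12}\big)\,dy=\Theta_0\,(\pi\log r+\gamma)+o(1),
\]
which gives the second line of \eqref{WP}.

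For fixed $\eps$, all these quantities are continuous on $H^1\times L^2$, so the data can be made smooth. General Cauchy data for $\psi$ are reached by a diagonal argument, using the continuity in Proposition \ref{P:KR}.

\end{document}
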